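\documentclass[leqno,12pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{weakisom}{Weak Isom-version Conjecture}
\newtheorem*{weakhom}{Weak Hom-version Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[theorem]
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}\newcommand{\cV}{\mathcal V}\newcommand{\cX}{\mathcal X}
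\newcommand{\bp}{\bullet}\newcommand{\ov}{\overline}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\wt}{wt}\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\gn}{gain}\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\Out}{Out}\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{Open Homomorphisms of Tame Fundamental Groups of Affine Curves in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the open homomorphisms between the tame fundamental groups of two affine hyperbolic curves of the same type over algebraically closed fields of characteristic $p$: every one of them is a specialization homomorphism. There is no restriction on the genus, on $p$, or on the base fields, and the result also holds for the maximal pro-solvable quotients. It follows that, over minimal base fields, every isomorphism of these groups is induced by an isomorphism of schemes. Thus the strong form of Grothendieck's anabelian conjecture for affine curves holds in characteristic $p$ with no Galois action. For the generic pointed curve of genus at least $3$, every outer automorphism of the geometric tame fundamental group comes from the absolute Galois group of the function field of the moduli space. The Homeomorphism Conjecture on the smooth locus, for all $g$ and all $n\geq1$, is a corollary.
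\end{abstract}

\tableofcontents

\section*{Introduction}

Let $X^\bp=(X,D_X)$ be a smooth pointed stable curve of type $(g,n)$ over an algebraically closed field $k$ of characteristic $p>0$. We do not order the marked points. Put $U_X=X\setminus D_X$, and let $\pi_1^{\rm t}(X^\bp)$ be its tame fundamental group.

Over finitely generated fields of characteristic $p$, Grothendieck's anabelian conjecture for affine curves was proved by A. Tamagawa and J. Stix (cf. \cite{T0}, \cite{St}). Their theorems say that every isomorphism of arithmetic fundamental groups has a geometric origin, and the proofs rest on the action of the Galois group of the base field. Tamagawa discovered that in characteristic $p$ the geometric fundamental group alone carries information about moduli (cf. \cite{T1}). One would like to know how much of Grothendieck's conjecture survives when the Galois action is forgotten.

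Let $M_{g,n,\F_p}$ be the coarse moduli space over $\F_p$ of smooth curves of type $(g,n)$. For a point $q$ of this space, let $\pi_1^{\rm t}(q)$ be the tame fundamental group of a geometric curve over $q$. The first conjecture below is due to Tamagawa (cf. \cite{T2}), and the second to Z. Hu, Y. Yang and R. Zong (cf. \cite{HYZ}).

\begin{weakisom}
If $\pi_1^{\rm t}(q_1)\cong\pi_1^{\rm t}(q_2)$, then $q_1=q_2$.
\end{weakisom}

\begin{weakhom}
If there is an open homomorphism $\pi_1^{\rm t}(q_1)\to\pi_1^{\rm t}(q_2)$, then $q_2$ lies in the closure of $q_1$.
\end{weakhom}

\noindent
In \cite{Y}, Yang topologized the set $\ov\Pi_{g,n}$ of isomorphism classes of admissible fundamental groups by means of their finite quotients. His {\it Homeomorphism Conjecture} identifies $\ov\Pi_{g,n}$ with the moduli space of stable curves modulo Frobenius equivalence. On the smooth locus the latter space is $|M_{g,n,\F_p}|$.

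These conjectures were proved for closed points in genus $0$ in \cite{T3}, \cite{HYZ} and \cite{Y}. For once-punctured elliptic curves over $\ov\F_p$ with $p\neq2$, see \cite{Sa} and the result announced in \cite{Y}. In higher genus, M. Raynaud, F. Pop, M. Sa\"idi and Tamagawa proved that only finitely many closed points share a fundamental group (cf. \cite{R3}, \cite{PS}, \cite{T4}).

All three conjectures concern the {\it existence} of a homomorphism. In this paper we determine {\it the homomorphisms themselves}. Let $X_i^\bp$, $i\in\{1,2\}$, be smooth pointed stable curves over algebraically closed fields $k_i$ of characteristic $p$. Let $\Pi_i$ denote $\pi_1^{\rm t}(X_i^\bp)$ for both $i$, or its maximal pro-solvable quotient for both $i$. Suppose that we are given
\begin{itemize}
\item a valuation ring $\cO$ of $k_1$, possibly $k_1$ itself, and a smooth model $\cX^\bp$ of $X_1^\bp$ over $\cO$;
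\item embeddings of $k_2$ and of the residue field of $\cO$ into an algebraically closed field $\Omega$, and an $\Omega$-isomorphism $\cX^\bp_\Omega\cong X^\bp_{2,\Omega}$.
\end{itemize}
These data define a surjection $\Pi_1\to\Pi_2$ up to conjugation (cf. \cite[Expos\'e XIII]{SGA1}). We call any homomorphism obtained in this way a {\it specialization homomorphism}. Our main result is the following.

\begin{theorem}\label{main}
Suppose that $X_1^\bp$ and $X_2^\bp$ have the same type $(g,n)$, with $n\geq1$. Then every open continuous homomorphism $\phi:\Pi_1\to\Pi_2$ is a specialization homomorphism.
\end{theorem}

Call $k$ {\it minimal} for $X^\bp$ if it is algebraic over the residue field of the moduli point of $X^\bp$. Every curve descends to a minimal field, and this does not change its tame fundamental group.

\begin{theorem}\label{isom}
Suppose that $U_{X_i}$ is affine and that $k_i$ is minimal for $X_i^\bp$, for $i\in\{1,2\}$. Then every isomorphism $\Pi_1\cong\Pi_2$ is induced, up to conjugation, by an isomorphism of schemes $U_{X_1}\cong U_{X_2}$. In particular, $\Aut(U_{X_1})\to\Out(\Pi_1)$ is surjective.
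\end{theorem}

\begin{remark}
Let $q$ be the moduli point of $X_1^\bp$. The group $\Aut(U_{X_1})$ is an extension of the absolute Galois group $G_{k(q)}$ by the finite group $\Aut_{k_1}(X_1^\bp)$. Suppose that the latter is trivial, as it is for the generic curve when $g\geq3$. Then the outer Galois representation
$$G_{k(q)}\longrightarrow\Out(\pi_1^{\rm t}(q))$$
is {\it surjective}. So the Galois action, which is part of the data in Grothendieck's conjecture, has an image which can be recovered from the geometric group. This is an analogue in characteristic $p$ of the question whether $G_{\mathbb Q}$ fills the Grothendieck--Teichm\"uller group.
\end{remark}

\begin{corollary}\label{weak}
(a) Let $n\geq1$. The Weak Isom-version and Weak Hom-version Conjectures hold. The maps from $|M_{g,n,\F_p}|$ to the spaces $\Pi_{g,n}$ and $\Pi_{g,n}^{\rm sol}$ of \cite{Y} are homeomorphisms.

(b) Let two pointed stable curves have isomorphic admissible fundamental groups. If one of them has a marked point or a node, then they are Frobenius equivalent in the sense of \cite[Definition 3.1]{Y}.
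\end{corollary}

\begin{remark}
Our method needs a cusp, so it says nothing about smooth curves with $n=0$. We do not treat non-injective homomorphisms involving singular curves. Nor do we claim that the map in Theorem \ref{isom} is injective.
\end{remark}

Let us describe the proof. A representation $V$ of the tame fundamental group of a curve $C$ defines a vector bundle $E(V)$ on $C$. Write $\gap(V)=-\mu_{\max}(E(V))$, where $\mu_{\max}$ is the largest slope of a subsheaf. Our first tool (Theorem \ref{gap}) rests on the following observation:
\begin{quote}
Up to a factor depending only on $p$, the generalized Hasse--Witt invariants of suitable twists of $V$ determine $\gap(V)$.
\end{quote}
The second tool (Theorem \ref{effective}) says that $\phi$ carries certain effective line bundles to effective line bundles. We deduce it from the first by using Heisenberg coverings, which test all the points of an abelian variety at once. We then apply it to theta functions on a product of Prym varieties. By prescribing zeros at torsion points, we express every polynomial relation among the projective coordinates of a Prym variety and of its Abel--Prym curve. Hence $\phi$ induces a homomorphism between the rings generated by these coordinates, and this produces the valuation.

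Several ingredients have earlier sources. The use of theta divisors to compute Hasse--Witt invariants is due to Raynaud and Tamagawa (cf. \cite{R1}, \cite{T3}). The bundles behind our Heisenberg coverings were introduced by Raynaud, who used them to construct non-ordinary coverings (cf. \cite{R1}, \cite{R2}). Lemma \ref{wronskian} adapts X. Sun's argument with the canonical filtration of \cite{JRXY} (cf. \cite{Su}). Lemma \ref{twist} is a variant of Faltings' criterion for semistability (cf. \cite{F}), and its divisibility step is modelled on the regularity lemma of \cite{IQS}. Encoding polynomials by incidence conditions goes back to von Staudt.

Section \ref{s1} fixes notation and recalls what we need from \cite{Y}. Section \ref{s2} studies subsheaves of Frobenius direct images. The two tools are proved in Sections \ref{s3} and \ref{s4}. Section \ref{s5} constructs the valuation at a finite level, and Section \ref{s6} completes the proofs.

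\section{Coverings, weights and line bundles}\label{s1}

In this section we set up the comparison between the two curves. From now on $\phi$ is as in Theorem \ref{main}. A {\it cusp} of a covering of $X_i$ is a point above a marked point.

\begin{theorem}\label{inertia}
The homomorphism $\phi$ is surjective. It maps inertia groups of cusps isomorphically onto inertia groups of cusps, and induces a bijection between the marked points. Through the identification of an inertia group with $\widehat\Z(1)^{p'}$, it induces a bijection between the roots of unity of $k_1$ and of $k_2$, and this bijection extends to an isomorphism between the algebraic closures of $\F_p$ in $k_1$ and $k_2$.
\end{theorem}

\begin{proof}
This is \cite[Lemma 4.3, Theorems 4.11 and 4.13]{Y}. For the full tame groups, see also \cite[Section 3]{HYZ}.
\end{proof}

The field isomorphism is independent of the cusp, because the relations among the inertia groups in the prime-to-$p$ abelianization form the diagonal copy of $\widehat\Z(1)^{p'}$. We use it to regard $\F=\ov\F_p$ as a subfield of both $k_1$ and $k_2$.

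An open subgroup $\Pi_{Y_2}\subseteq\Pi_2$ and its inverse image $\Pi_{Y_1}$ define smooth projective curves $Y_2\to X_2$ and $Y_1\to X_1$. We call the pair $Y=(Y_1,Y_2)$ {\it a curve of the tower}, and $Y_i$ its $i$th {\it side}. By Theorem \ref{inertia} we may identify the cusps of the two sides, compatibly with covering maps, deck transformations and ramification indices. So the two sides have the same genus, and $\Pi_{Y_1}\to\Pi_{Y_2}$ is bijective on maximal prime-to-$p$ quotients.

A {\it representation} on $Y$ is a finite-dimensional continuous representation $V$ of this common quotient over $\F$. Inflation gives
\begin{equation}\label{infl}
\dim H^1(\Pi_{Y_1},V)\geq\dim H^1(\Pi_{Y_2},V).
\end{equation}

Next, work on one side. Let $Z\to C$ be a Galois covering with group $G$ of order prime to $p$, \'etale outside a finite set $S$. For a $G$-equivariant vector bundle $\cE$ on $Z$, let $\ov\cE$ be the bundle of invariant sections on $C$. This functor is exact. It matches $G$-stable subbundles of $\cE$ with subbundles of $\ov\cE$. It commutes with $F_*$, where $F$ is the absolute Frobenius.

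At a point above $P\in S$ with ramification index $e$, choose a parameter $x$ and a local basis of $\cE$ which are eigenvectors for inertia. The {\it weight} of a basis vector $v$ is the number $a\in[0,1)\cap\frac1e\Z$ for which $x^{ea}v$ is invariant. Modulo $1$, weights add under tensor products and are multiplied by $p$ under $F^*$. Let $\wt\cE$ be the sum of all the weights over all $P\in S$. Then
\begin{equation}\label{degree}
\deg\ov\cE=\deg\cE/\#G-\wt\cE .
\end{equation}
For a representation $V$ of $G$, put $E(V)=\ov{\cO_Z\otimes_\F V}$. If $V$ is defined over $\F_{p^f}$, then $F^f$ acts on $H^1(C,E(V))$. By Artin--Schreier theory on $Z$,
\begin{equation}\label{AS}
\dim H^1(\Pi_C,V)=\text{the stable rank of $F^f$ on }H^1(C,E(V)).
\end{equation}
A representation on a curve of the tower has the same weights on both sides.

Let $\cP(Y_i)$ be the group of pairs $(\cN,\alpha)$, where $\cN\in\Pic(Y_i)$, where $\alpha$ is a $\Z_{(p)}$-divisor supported on the cusps, and where $\cN^m(m\alpha)$ is trivial for some $m$ prime to $p$. Every $\alpha$ of integral degree occurs. By Kummer theory, such a pair amounts to a character $\psi$ together with a lift $\alpha$ of its weights modulo $1$; the relation is $E(\psi)=\cN(\lfloor\alpha\rfloor)$. So $\phi$ identifies $\cP(Y_1)$ with $\cP(Y_2)$, compatibly with pull-backs and deck transformations. We write $\cP(Y)$ for this group, and $\cN_i$ for the line bundle on the $i$th side.

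In particular, the prime-to-$p$ torsion points of $\Pic^0(Y_1)$ and $\Pic^0(Y_2)$ are identified. This identification preserves Weil pairings. Indeed, these are cup products, and the canonical generator of $H^2(Y_i,\mu_N)$ is the class of the central extension defined by the inertia group of one cusp.

We often omit pull-backs of bundles from the notation.

\begin{lemma}\label{torsion}
A proper closed subset of an abelian variety of dimension $b$ contains $O(N^{2b-2})$ points of order dividing $N$, for $N$ prime to $p$.
\end{lemma}

\begin{proof}
We may take the subset to be a divisor $\Theta$. The number of points is at most the multiplicity at $0$ of $[N]_*\Theta$, which is numerically equivalent to $N^{2b-2}\Theta$.
\end{proof}

\section{Subsheaves of Frobenius direct images}\label{s2}

In this section we work on a single curve. We show that a subsheaf of large Euler characteristic in an iterated Frobenius cokernel is close to one built from a decreasing chain of subbundles. The constants do not depend on the rank.

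\begin{lemma}\label{wronskian}
Let $\cE$ be a vector bundle on a smooth projective curve of genus $g\geq1$. Let $Q=p^f$ with $f\geq1$, and let $\cG\subseteq F^f_*\cE$ be a subbundle. There are canonical subbundles $U_i\subseteq\cE$ of ranks $u_i$, for $0\leq i<Q$, with the following properties.

(a) $U_{Q-1}\subseteq U_i\subseteq U_0$ and $\cG\subseteq F^f_*U_0$. Moreover $U_{Q-1}$ is the largest subbundle with $F^f_*U_{Q-1}\subseteq\cG$.

(b) $Q\chi(\cG)\leq\sum_i\deg U_i-(g-1)(Qu_0+u_1-u_{Q-1})$.

(c) $\chi(\cG)\leq\chi(U_i)-\frac12(g-1)(u_0-u_{Q-1})$ for some $i$.
\end{lemma}

\begin{proof}
The powers of the ideal of the diagonal filter $F^{f*}F^f_*\cE$, with quotients $\cE\otimes\Omega^i$ for $0\leq i<Q$. Let $U_i\otimes\Omega^i$ be the saturation of the $i$th graded piece of $F^{f*}\cG$. Taking degrees gives
\begin{equation}\label{W}
Q\chi(\cG)\leq\sum_i\deg U_i-(g-1)\sum_iu_i(Q-2i).
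\end{equation}
Let $K$ be the function field, $x$ a separating element, and $\epsilon=x\otimes1-1\otimes x$. Generically, $U_i$ consists of the coefficients $v_i$ of the elements $\sum_{l\geq i}\epsilon^l(1\otimes v_l)$ of $K\otimes_{K^Q}\cG$. This space is stable under the Hasse derivatives of order $<Q$ on the left factor. Hence $U_i\subseteq U_j$ whenever $p\nmid\binom ij$. For the same reason, $\epsilon^{Q-1}(1\otimes v)$ lies in this space only if $v\in\cG$. This gives (a).

Call $I\subseteq[0,Q)$ {\it closed} if it is non-empty and stable under lowering $p$-adic digits. By Lucas' theorem, the sets $\{i:u_i\geq\nu\}$ with $1\leq\nu\leq u_0$ are closed. We claim that every closed $I$ satisfies
$$\sum_{i\in I}(Q-2i)\geq Q,$$
with strict inequality if $1\in I$ and $Q-1\notin I$. This is clear for $Q=1$. In general, the sets $I_a=\{j:a+pj\in I\}$ are closed for $0\leq a\leq b$ and empty for $b<a<p$, for some $b$. By induction,
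$$\sum_{i\in I}(Q-2i)\geq\sum_{a\leq b}(Q-2a\,\#I_a)\geq\frac{(b+1)(p-b)}{p}\,Q\geq Q.$$
If $b>0$, equality forces $b=p-1$ and $\#I_b=Q/p$. This proves the claim, and (b) follows from (\ref{W}).

Finally, let $I$ be closed and proper. The sum $\sum_{i\in I}(Q-1-2i)$ is at least $Q-\#I$. It is unchanged when $I$ is replaced by the closed set $\{Q-1-i:i\notin I\}$, so it is at least $Q/2$. For $I=[0,Q)$ it is zero. Thus (\ref{W}) gives
$$Q\chi(\cG)\leq\sum_i\chi(U_i)-\tfrac Q2(g-1)(u_0-u_{Q-1}),$$
which proves (c).
\end{proof}

Let $Z\to C$, $G$ and $S\neq\emptyset$ be as in Section \ref{s1}, and let $g\geq2$ now denote the genus of $C$. Let $V$ be a representation of $G$. Put $\cV=\cO_Z\otimes V$ and $\cV_t=F^{t*}\cV$. All subsheaves below are $G$-stable. For a subbundle $\cM\subseteq\cV_t$, put
$$\df\cM=-\deg\cM/\#G\geq0,\qquad\gn\cM=\wt\cM-\wt F^*\cM.$$
Put $\cB_t=F^t_*\cO_Z/\cO_Z$. By (\ref{degree}),
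\begin{equation}\label{onestep}
\chi(\ov{\cB_1\otimes\cM})=\gn\cM-(p-1)\df\cM.
\end{equation}
The bundle $\cB_f\otimes\cV$ is filtered by the $\cB_t\otimes\cV$, and $(\cB_{t+j}/\cB_t)\otimes\cV=F^t_*(\cB_j\otimes\cV_t)$.

Let $\cH\subseteq\cB_f\otimes\cV$ be a subbundle, and put $\cH_t=\cH\cap(\cB_t\otimes\cV)$. For $0\leq t<f$, let $\cM_t\subseteq\cV_t$ be the largest subbundle such that $F^t_*(\cB_1\otimes\cM_t)$ is generically contained in $\cH_{t+1}/\cH_t$. For $t\geq1$, put
$$a_t=\rk\bigl(\cM_t/(\cM_t\cap F^*\cM_{t-1})\bigr),\qquad b_t=\rk\bigl(F^*\cM_{t-1}/(\cM_t\cap F^*\cM_{t-1})\bigr).$$

\begin{lemma}\label{twostep}
There are constants $c,c_1>0$, depending only on $p$, such that if $g-1\geq c_1\#S$, then
\begin{align*}
\chi(\ov\cH)&\leq\gn\cM_0-c\df\cM_0&&\text{if }f=1,\\
\chi(\ov\cH)&\leq\gn\cM_0+\gn\cM_1-c\df\cM_0-\#S\cdot a_1&&\text{if }f=2.
\end{align*}
\end{lemma}

\begin{proof}
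All implied constants depend only on $p$. For an equivariant bundle $\cE$, put $\Delta(\cE)=\chi(\ov\cE)-\chi(\cE)/\#G$. This is additive and invariant under $F_*$. By (\ref{degree}) and the Riemann--Hurwitz formula, $|\Delta(\cE)|\leq\#S\rk\cE$. Also $\Delta(\cB_1\otimes\cM)=\gn\cM$.

Put $\Lambda=-\chi(\cH)/\#G$ and $Q=p^f$. Apply Lemma \ref{wronskian} on $Z$ to the inverse image $\cG\subseteq F^f_*\cV_f$ of $\cH$. Since $\cG\supseteq\cV$, we have $u_0=\dim V$. Since $\cV_f$ is trivial, every $\deg U_i$ is at most $0$. With $N=U_{Q-1}$ and $\delta=u_1-u_{Q-1}$, we obtain
\begin{equation}\label{loss}
Q\Lambda\geq\df N+(g-1)\delta.
\end{equation}

Let $\partial=d/dx$ act on the generic fibre of the trivial bundle $\cV_f$. For $v\in\cG$, subtract from $1\otimes v$ the element of $K\otimes_{K^Q}\cV$ with the same constant term. The result has coefficient $-\partial v$ at $\epsilon$. So $\partial\cG\subseteq U_1$, and in particular $\partial N\subseteq U_1$.

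Let $N^{(l)}$ be the subbundle of those $v$ with $v,\partial v,\dots,\partial^lv\in N$. Then $N/N^{(1)}$ has rank at most $\delta$. For $l\geq1$, the operator $\partial$ embeds $N^{(l)}/N^{(l+1)}$ generically in $N^{(l-1)}/N^{(l)}$, so these quotients also have rank at most $\delta$. Moreover $N^{(l)}/N^{(l+1)}$ is a subsheaf of $(\cV_f/N^{(l)})\otimes\Omega_Z$. Hence
$$\df N^{(l+1)}\leq2\df N^{(l)}+(2g-2+\#S)\delta.$$
As $\partial^p=0$, the subbundle $N^{(p-1)}$ is horizontal. By Cartier descent it equals $F^*\cM$ for a subbundle $\cM\subseteq\cV_{f-1}$. By (\ref{loss}),
\begin{equation}\label{near}
\df\cM=O(\Lambda),\qquad\rk(U_1/F^*\cM)=O(\Lambda/(g-1)).
\end{equation}

The sheaf $\cH/\cH_{f-1}$ contains the subbundle $F^{f-1}_*(\cB_1\otimes\cM)$. The differential embeds the quotient in $F^f_*((U_1/F^*\cM)\otimes\Omega_Z)$. Therefore $\cM\subseteq\cM_{f-1}$ has corank $O(\Lambda/(g-1))$, and
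$$\Delta(\cH/\cH_{f-1})=\gn\cM_{f-1}+O(\#S\,\Lambda/(g-1)).$$
If $f=1$, then $\cM=\cM_0$, because $N^{(p-1)}$ is the largest horizontal subbundle of $N$. The first inequality now follows from $\chi(\ov\cH)=\Delta(\cH)-\Lambda$.

Let $f=2$, and let $\Lambda'$ and $N'$ be the objects attached to $\cH_1$. Applying (\ref{loss}) to the saturation of $\cH+\cB_1\otimes\cV$ shows that $\chi(\cH/\cH_1)\leq0$. So $\Lambda'\leq\Lambda$. We have $F_*\cM\subseteq\cG\cap F_*\cV_1$, so $\cM\subseteq N'$. Now (\ref{near}) for $\cH_1$ gives $a_1=O(\Lambda/(g-1))$ and $\df\cM_0=O(\Lambda)$. Finally,
$$\chi(\ov\cH)=\gn\cM_0+\gn\cM_1-\Lambda+O(\#S\,\Lambda/(g-1)).$$
For $c_1$ large and $c$ small, the term $-\Lambda$ absorbs the error, $\#S\cdot a_1$ and $c\df\cM_0$.
\end{proof}

Call a subbundle of $\cV_t$ {\it proper} if it is neither $0$ nor $\cV_t$.

\begin{proposition}\label{chain}
After enlarging $c_1$, the following holds. Suppose that $g-1\geq c_1\#S$. Let $0<\varepsilon\leq1$ be such that $c\df\cM\geq\varepsilon$ for every proper subbundle $\cM$ of every $\cV_t$. Then for all $f\geq2$ and all $\cH$,
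$$\chi(\ov\cH)\leq\sum_{t=0}^{f-1}\gn\cM_t-\frac c2\df\cM_0-\frac{\#S}2\sum_{t=1}^{f-1}a_t-\frac\varepsilon2\,\#\{t\leq f-2:\cM_t\text{ is proper}\}.$$
\end{proposition}

\begin{proof}
Put $\varepsilon_t=\varepsilon$ if $\cM_t$ is proper, and $\varepsilon_t=0$ otherwise. We claim that
\begin{equation}\label{pair}
\chi(\ov\cH_{t+2})-\chi(\ov\cH_t)\leq\gn\cM_t+\gn\cM_{t+1}-\#S\cdot a_{t+1}-\varepsilon_t .
\end{equation}
For $t=0$ this is Lemma \ref{twostep}. For $t>0$, let $\cH'$ be the saturation of $\cH_{t+2}/\cH_t$ in $F^t_*(\cB_2\otimes\cV_t)$. Apply Lemma \ref{wronskian} on $C$ to $\ov{\cH'}$. We obtain subbundles $U^-\subseteq U\subseteq U^+$ of $\cB_2\otimes\cV_t$ such that, with $u=\rk(U^+/U^-)$,
$$F^t_*U^-\subseteq\cH'\subseteq F^t_*U^+,\qquad\chi(\ov{\cH'})\leq\chi(\ov U)-\tfrac12(g-1)u.$$
The pair $(\cM_t,\cM_{t+1})$ lies between the pairs of subbundles attached to $U^-$ and $U^+$, and so does the pair attached to $U$. The ranks of the two extreme pairs differ by $O(u)$, since membership can be tested on a basis of the generic fibre of $\cB_1$ or $F_*\cB_1$. So the right side of (\ref{pair}) differs by $O(\#S\cdot u)$ from the same expression for $U$. Lemma \ref{twostep} for $U$ now gives (\ref{pair}), if $c_1$ is large.

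In the same way, $\chi(\ov\cH_f)-\chi(\ov\cH_{f-1})\leq\gn\cM_{f-1}$. Add this inequality, Lemma \ref{twostep} for $\cH_1$, and (\ref{pair}) for $0\leq t\leq f-2$. The left sides add up to $2\chi(\ov\cH)$.
\end{proof}

\section{Comparison of maximal slopes}\label{s3}

In this section we prove the first tool. We begin by turning bounds on slopes into vanishing statements.

\begin{lemma}\label{twist}
Let $C$ be a smooth projective curve of genus $g\geq2$, and let $r\geq1$.

(a) For each prime $\ell\neq p$ with $\ell>r(r+1)/2$, there is an \'etale $(\Z/\ell)^2$-covering $C'\to C$ with the following property. If $\cF$ is a bundle of rank $r$ on $C$ with $\mu_{\max}(\cF)\leq g-1$, then $H^0(C',\cF\otimes L)=0$ for general $L\in\Pic^0(C')$.

(b) Let $\{\cF_y\}$ be a family of bundles on $C$, parametrized by a variety, with $\mu_{\max}(\cF_y)\leq-1$ for all $y$. There is a bundle $\cG$ of slope at least $g-\frac12$ such that $H^0(C,\cG\otimes\cF_y)=0$ for all $y$.
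\end{lemma}

\begin{proof}
(a) Choose an \'etale covering of $C$ whose group is the Heisenberg group of order $\ell^3$, and let $C'$ be its quotient by the centre. The pull-back of $\cF$ to $C'$ has no subsheaf with $\chi>0$.

For general $L\in\Pic^d(C')$, put $h(d)=h^0(\cF\otimes L)$. Let $\cF_L\subseteq\cF$ be the subbundle such that $\cF_L\otimes L$ is generically generated by these sections, and let $r(d)$ be its rank. Removing a general point gives $h(d)-h(d-1)=r(d)$ and $r(d-1)\leq r(d)$.

Suppose that $r(d-1)=r(d)>0$ for some $d\leq0$. Then $\cF_L=\cF_{L(-x)}=\cF_{L(y-x)}$ for general $L,x,y$. By iteration, $\cF_L$ is a fixed subbundle $\cF'$. As $h^0(\cF'\otimes L)$ is constant near a general $L$, the cup product
$$H^0(\cF'\otimes L)\otimes H^1(\cO)\to H^1(\cF'\otimes L)$$
vanishes. By Serre duality, every map $\cF'\otimes L\to\Omega$ kills all global sections, and hence is zero. So $0<h(d)=\chi(\cF'\otimes L)\leq0$, which is absurd. It follows that
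$$h(0)=\sum_{d\leq0}r(d)\leq r(r+1)/2<\ell.$$

It remains to show that $\ell$ divides $h(0)$. A faithful character of the centre gives $L_0\in\Pic^0(C')$ on which the Heisenberg group acts with that central character. Let $(R,\mathfrak m)$ be the complete local ring of $\Pic^0(C')$ at $0$, and let $L_R$ be the universal line bundle over $R$. Since $1+\mathfrak m$ is uniquely $\ell$-divisible, the diagonal action of $(\Z/\ell)^2$ on $C'_R$ lifts to $L_R$. So the Heisenberg group acts semilinearly, with a faithful central character, on the $R$-module $H=H^0(\cF\otimes L_0\otimes L_R)$, which has rank $h(0)$. Every $\dim\mathfrak m^jH/\mathfrak m^{j+1}H$ is therefore divisible by $\ell$. The rank of $H$ is an iterated difference of these dimensions for large $j$, so it is divisible by $\ell$ too.

(b) Fix $P\in C$, let $b$ be the dimension of the variety, and take $\ell$ as in (a) with $\ell^2\geq2b$. Let $\Theta_y^j\subseteq\Pic^{-j}(C')$ be the locus where $\cF_y(gP)\otimes L$ has a non-zero section. By (a), $\Theta_y^0$ is a proper subset. Since $\Theta_y^{j+1}+C'\subseteq\Theta_y^j$, and $C'$ generates its Jacobian, $\Theta_y^j$ has codimension greater than $j$. So some $L\in\Pic^{-b}(C')$ avoids every $\Theta_y^b$. Take for $\cG$ the direct image of $L$, twisted by $gP$.
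\end{proof}

A non-empty set $R$ of cusps of a curve $C$ of the tower is {\it sparse} if $C$ has at least $33\,\#R$ cusps and genus at least $33c_1\#R+1$. The inverse image of a sparse set under an \'etale covering is sparse. For a representation $V\neq0$ on $C$, put $\gap_i(V)=-\mu_{\max}(E(V))$, computed on $C_i$. By (\ref{degree}), this is the minimum of $(\df\cM+\wt\cM)/\rk\cM$ over the non-zero subbundles $\cM\subseteq\cV$.

\begin{theorem}\label{gap}
There is $\lambda>0$, depending only on $p$, such that $\gap_1(V)\geq\lambda\gap_2(V)$ for every representation $V$ which is unramified outside a sparse set $R$.
\end{theorem}

\begin{proof}
Put $\rho=\#R$ and $c'=\min(1/p,c/2)$. We prove the following statement.
\begin{quote}
If $V$ is irreducible, and $\eta$ is an integer with $1\leq\eta\leq c'\gap_2(V)$, then $\gap_1(V)\geq\eta/2p$.
\end{quote}
By semisimplicity, this gives $2p\gap_1(V)\geq c'\gap_2(V)-1$ for every $V$. An \'etale pull-back multiplies both gaps by its degree, so the theorem follows with $\lambda=c'/2p$. Note that $\eta\leq\gap_2(V)\leq\rho$.

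\smallskip
{\it Step 1: an auxiliary character.} Choose a set of cusps $S\supseteq R$ with $\#S=33\rho$. Let $f$ be a large integer such that $V$ is defined over $\F_Q$, where $Q=p^f$. For $t\in\Z/f$, put
$$\sigma_0=8\rho+\eta,\qquad\sigma_1=8\rho,\qquad\sigma_t=16\rho\quad(t\neq0,1).$$
Choose digits $d_{P,t}\in\{0,\dots,p-1\}$, for $P\in S$, with $\sum_Pd_{P,t}=p\sigma_t-\sigma_{t+1}$. For $P\in R$, we require $d_{P,0}=p-1$ and $d_{P,t}=0$ for $t\neq0$. For all $P$, we require $d_{P,1}\leq p-2$. The $32\rho$ points of $S\setminus R$ leave enough room for this.

The numbers $c_{P,t}=\sum_{j\geq0}d_{P,t+j}p^{-j-1}$ lie in $[0,1)\cap\frac1{Q-1}\Z$, and $\sum_Pc_{P,t}=\sigma_t$. So there is a character $\psi$, with values in $\F_Q$ and unramified outside $S$, such that $\psi^{p^t}$ has weights $c_{P,t}$.

We apply Section \ref{s2} to $V'=V\otimes\psi$. Twisting by $\psi$ does not change the stable subbundles or their degrees. These subbundles come from the covering defined by $V$, and the proper ones have negative degree because $V$ is irreducible. So $\varepsilon$ can be chosen independently of $f$.

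Let $\cM$ be an equivariant bundle which is a subquotient of $\cV'_t$ by subbundles. Its weights at $P$ are the fractional parts $\{p^ta+c_{P,t}\}$, where $a$ runs through a sub-multiset of the weights of $V$ at $P$. Summing over these $P$ and $a$, put
$$w(\cM)=\sum a,\qquad\nu_u(\cM)=\sum\bigl(\{p^ua+c_{P,u}\}-\{a+c_{P,0}\}\bigr).$$
These functions are additive and unchanged by $F^*$. We have $\nu_0=\nu_f=0$, and $\gn\cM=\nu_t(\cM)-\nu_{t+1}(\cM)$ for $\cM\subseteq\cV'_t$. Since $a=0$ outside $R$,
\begin{equation}\label{nu}
|\nu_1|\leq3\rho\rk,\qquad5\rho\rk\leq\nu_u\leq10\rho\rk\quad(2\leq u<f).
\end{equation}
For $P\in R$, the numbers $c_{P,0}$ and $c_{P,1}$ tend to $1-1/p$ and $0$ as $f\to\infty$. So for large $f$ we have $\nu_1(\cM)=-\eta\rk\cM+\sum\kappa(a)$, where $\kappa(a)=(p-1)a$ for $a<1/p$, and $\kappa(a)=\{pa\}+1-a$ for $a>1/p$. In both cases $a/p\leq\kappa(a)\leq2pa$. Hence
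\begin{equation}\label{nuone}
w(\cM)/p\leq\nu_1(\cM)+\eta\rk\cM\leq2p\,w(\cM).
\end{equation}

\smallskip
{\it Step 2: semistability on the second side.} Put $\cF=\ov{\cB_f\otimes\cV'}=F^f_*E(V')/E(V')$, so that $\chi(\cF)=0$. We show that every subbundle $\ov\cH\subseteq\cF$ on $C_2$ has $\chi(\ov\cH)\leq0$. Summation by parts gives
$$\sum_{t=0}^{f-1}\gn\cM_t=\sum_{t=1}^{f-1}\bigl(\nu_t(\cM_t)-\nu_t(\cM_{t-1})\bigr).$$
For $t\geq2$, the summand is at most $10\rho a_t-5\rho b_t$. So Proposition \ref{chain} gives
$$\chi(\ov\cH)\leq\nu_1(\cM_1)-\nu_1(\cM_0)-\frac c2\df\cM_0-6\rho\sum_{t\geq1}a_t-5\rho\sum_{t\geq2}b_t-\frac\varepsilon2m,$$
where $m$ is the number of $t\in[1,f-2]$ for which $\cM_t$ is proper. There are three cases.

If $m=f-2$, the right side is at most $6\rho\dim V-\varepsilon(f-2)/2$. This is negative for large $f$.

If $\cM_t=\cV'_t$ for some $t\geq1$, then $\cM_0$ and $\cM_1$ have corank at most $\sum a_t$. So $\nu_1(\cM_1)-\nu_1(\cM_0)\leq6\rho\sum a_t$ by (\ref{nu}).

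If $\cM_t=0$ for some $t\geq1$, then $\nu_1(\cM_1)\leq3\rho\rk\cM_1\leq3\rho\sum_{t\geq2}b_t$. Moreover, by (\ref{nuone}) and the choice of $\eta$,
$$-\nu_1(\cM_0)-\frac c2\df\cM_0\leq\eta\rk\cM_0-c'\bigl(w(\cM_0)+\df\cM_0\bigr)\leq0.$$
In each case $\chi(\ov\cH)\leq0$.

\smallskip
{\it Step 3: passage to the first side.} Take $C'\to C$ as in Lemma \ref{twist} (a) on the second side. By Lemma \ref{torsion}, for large $j$ there is $L\in\Pic^0(C'_2)$, of order dividing $Q^j-1$, such that no $\cF\otimes L^{Q^l}$ has any cohomology. Let $V''$ be the twist of $V'|_{C'}$ by the character of $L$. Then $F^{fj}$ is bijective on $H^1(C'_2,E(V''))$.

The space $H^1(C'_i,E(V''))$ has the same dimension on both sides, since the degrees agree and $H^0$ is given by the invariants of $V''$. By (\ref{infl}) and (\ref{AS}), $F^{fj}$ is bijective on it for $i=1$ too. So the first factor $F^f$ is injective on $H^1$, and it is bijective on $H^0$. Hence $H^0(C'_1,\cF\otimes L)=0$, and $\cF$ has no subsheaf with $\chi>0$ on $C_1$.

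By (\ref{onestep}) and (\ref{nuone}), every subbundle $\cM\subseteq\cV'$ on the first side now satisfies
$$0\geq-\nu_1(\cM)-(p-1)\df\cM\geq\eta\rk\cM-2p\bigl(w(\cM)+\df\cM\bigr).$$
Thus $\gap_1(V)\geq\eta/2p$.
\end{proof}

\begin{corollary}\label{push}
Let $\varpi:T\to C$ be a Galois covering in the tower, of degree prime to $p$, which is \'etale outside a sparse set $R$. Let $(\cN,\beta-\varpi^*\alpha)\in\cP(T)$. Suppose that $\alpha$ is supported on $R$, and that $\beta$ is supported over $R$ and has coefficients in $[0,1)$. Then
$$\deg\alpha-\mu_{\max}(\varpi_*\cN_1)\geq\lambda\bigl(\deg\alpha-\mu_{\max}(\varpi_*\cN_2)\bigr).$$
\end{corollary}

\begin{proof}
Let $V$ be induced from the character of the given pair. After an \'etale pull-back, we may assume that $\deg\alpha$ is an integer. Twist $V$ by the character of a pair $(M,\alpha)\in\cP(C)$. The associated bundle on the $i$th side is $\varpi_*\cN_i\otimes M_i$, and Theorem \ref{gap} applies.
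\end{proof}

\section{Theta functions and effective divisors}\label{s4}

In this section we prove the second tool. Let $Z$ be a curve of the tower, with a cusp $z_0$.

\begin{definition}
A {\it theta datum} on $Z$ consists of non-zero abelian subvarieties $A_i\subseteq\Pic^0(Z_i)$, and symmetric ample line bundles $\cL_i$ on their duals $B_i$, subject to two conditions.

(i) $A_1$ and $A_2$ have the same prime-to-$p$ torsion points. By duality, this identifies the prime-to-$p$ torsion points of $B_1$ and $B_2$.

(ii) The isogenies $\varphi_{\cL_i}:B_i\to A_i$ have degree prime to $p$, and agree on these points.
\end{definition}

Here is the basic example. Let $\sigma$ be a deck transformation of prime order $\ell\neq p$, and let $A_i$ be its Prym variety, the image of $1-\sigma$. Then $B_i$ is the quotient of the Jacobian by the image of $\sum\sigma^j$. The endomorphism $\ell-\sum\sigma^j$ induces a polarization $B_i\to A_i$ of $\ell$-power degree. Take $\varphi_{\cL_i}$ to be a fixed prime-to-$p$ multiple of it. Condition (ii) holds because the Weil pairings agree.

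Fix a theta datum. We drop the index $i$ from statements which apply to each side. Let $a:Z\to B$ be the morphism with $a(z_0)=0$ for which $a^*$ is the inclusion of $A=\Pic^0(B)$. The numbers $h^0(\cL)$ and $\deg a^*\cL$ are the same on both sides. Indeed, the first is the square root of $\deg\varphi_\cL$, and the second is half the trace of the associated endomorphism of the Jacobian.

For $N$ prime to $p$, put $Z_N=Z\times_{B,[N]}B$, with second projection $a_N:Z_N\to B$. This is a curve of the tower, \'etale over $Z$ with group $B[N]$. We normalize it so that the cusps $(z_0,0)$ correspond on the two sides. Then the cusps $(z_0,x)$ correspond for all $x\in B[N]$. The pull-back of $L\in A$ from $Z$ to $Z_N$ is $a_N^*(L^N)$.

\begin{lemma}\label{FM}
Work on one side. Fix a vector bundle $\cF$ on $Z$, and $\xi\in\Pic^0(B)$. The following hold for all large $N$ prime to $p$.

(a) For every $M\in\Pic^0(Z)$, the space $H^0(Z_N,\cF\otimes M\otimes a_N^*\cL)$ is non-zero if and only if $H^0(Z,\cF\otimes M\otimes L)\neq0$ for some $L\in A$.

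(b) The map $H^0(B,\cL\otimes\xi)\to H^0(Z_N,a_N^*(\cL\otimes\xi))$ is bijective.
\end{lemma}

\begin{proof}
Put $b=\dim A$. By \cite[Theorem 2.2, (3.4), Proposition 3.11]{Mu}, there is a bundle $\cE$ on $A$ with $\varphi_\cL^*\cE\cong\cL^{\oplus h^0(\cL)}$, such that $[N]_*\cL$ is the Fourier--Mukai transform of $[N]^*\cE^\vee[b]$.

Let $K=[K^0\to K^1]$ be a complex of bundles on $A$ which computes the cohomology of the family $\cF\otimes M\otimes L$, $L\in A$. Let $\cQ$ be the cokernel of $K^{1\vee}\to K^{0\vee}$. Its fibre at $L$ is dual to $H^0(\cF\otimes M\otimes L)$. The projection formula and Serre duality give
$$H^0(Z_N,\cF\otimes M\otimes a_N^*\cL)^\vee=\mathbb H^b(A,K\otimes[N]^*\cE^\vee)^\vee=\mathbb H^0(A,K^\vee\otimes[N]^*\cE).$$
Since $\deg\varphi_\cL$ is prime to $p$, cohomology on $A$ is a direct summand of the cohomology of the pull-back to $B$. On $B$, the bundle $[N]^*\cE$ becomes a sum of copies of $\cL^{N^2}$. By Serre vanishing, for large $N$ the space above is therefore $H^0(A,\cQ\otimes[N]^*\cE)$. Its dimension is the Euler characteristic of this sheaf, which is positive exactly when $\cQ\neq0$. As $M$ varies, the cohomology sheaves of $K^\vee$ form a bounded family, so the bound on $N$ is uniform. This proves (a).

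Take $\cF=\cO$ and $M\in A$ with $M^N=\xi$. Then $\cQ$ is the structure sheaf of the point $M^{-1}$. This point is reduced because $\operatorname{Lie}A\to H^1(Z,\cO)$ is injective. So both spaces in (b) have dimension $\rk\cE$. The map is injective by Lemma \ref{torsion}, since the image of $a_N$ contains $B[N]$.
\end{proof}

\begin{lemma}\label{transport}
Let $(\cN,\alpha)\in\cP(Z_N)$, where $\alpha$ is pulled back from $Z$, and $\cN_1=a_N^*\cL_1\otimes M_1$ with $M_1\in\Pic^0(Z_1)$. Then $\cN_2=a_N^*\cL_2\otimes M_2$ for some $M_2\in\Pic^0(Z_2)$. Such a pair exists with $\alpha$ the pull-back of $-N^{-2}\deg(a^*\cL)\,z_0$.
\end{lemma}

\begin{proof}
The bundle $a_N^*\cL_1^{N^2}$ is the pull-back of $a^*\cL_1$. So the last assertion follows from the divisibility of $\Pic^0(Z_1)$. Two pairs as in the statement differ by an element of $\cP(Z)$, so it is enough to treat one of them.

Put $N'=N^2$, and take such a pair on $Z_{N'}$, with bundles $\cN'_i$. For $\gamma\in B[N']$,
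$$\gamma^*\cN'_1\otimes\cN_1'^{-1}=a_{N'}^*\varphi_{\cL_1}(\gamma).$$
The right side is the pull-back of a prime-to-$p$ torsion point of $A_1$, so the same identity holds on the second side. Hence the class of $\cN'_2\otimes a_{N'}^*\cL_2^{-1}$ is invariant under $B[N']$. Since $N'$ kills $H^2(B[N'],k_2^\times)$, its $N'$th power descends to a line bundle $M$ on $Z_2$, which has degree $0$.

Now $a_{N'}^*\cL^{N'}$ is the pull-back of $a_N^*\cL$. So $\cN'^{N'}$ is the pull-back of a pair $\cN$ on $Z_N$ as in the statement, and $\cN_2\otimes a_N^*\cL_2^{-1}\otimes M^{-1}$ becomes trivial on $Z_{N'}$. This bundle is given by a character of a subgroup of $B[N']$. The character extends to $B[N']$, so the bundle comes from $\Pic^0(Z_2)$.
\end{proof}

\begin{theorem}\label{effective}
Let $\pi:Y\to W$ be a Galois covering in the tower which is \'etale outside a sparse set $R$. Suppose that its group $G$ has order $d$ prime to $p$ and is generated by inertia groups. Let $(\cN,-\pi^*\alpha)\in\cP(Y)$, where $\alpha$ is supported on $R$ and $\deg\alpha<\lambda/2$. Let $D$ be an effective divisor supported over $R$.

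If $\cN_1(-D)\otimes\pi^*M_1$ is effective for some $M_1\in\Pic^0(W_1)$, then $\cN_2(-D)\otimes\pi^*M_2$ is effective for some $M_2\in\Pic^0(W_2)$.
\end{theorem}

\begin{proof}
Put $d_0=\deg\cN(-D)\geq0$. Let $\ell\nmid pd$ be a prime larger than $2d_0+2d$ and larger than the coefficients of $D$. Choose an \'etale cyclic covering $C\to W$ of degree $\ell$, with group $\langle\tau\rangle$. Put $Z=Y\times_WC$, with projections $\rho:Z\to Y$ and $\pi':Z\to C$. Give $Z$ the theta datum of the Prym variety $A$ of $\tau$, and take $z_0$ over $R$.

\smallskip
{\it Step 1: a root of $\cN(-D)$.} Lift an effective divisor of $\cN_1(-D)\otimes\pi^*M_1$ point by point to $Z_1$, and twist by an $\ell$th root of $M_1^{-1}$. We obtain a line bundle $\cN_0$ with norm $\cN_1(-D)$. The bundle $\cN_0^\ell\otimes\rho^*\cN_1(-D)^{-1}$ has trivial norm, so its $\ell$th power lies in $A_1$. Since $A_1$ is divisible, some twist $\cN'_1$ of $\cN_0$ by a point of $A_1$ satisfies $\cN_1'^{\ell^2}=\rho^*\cN_1(-D)^\ell$. Thus
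$$\bigl(\cN',\ \ell^{-1}\rho^*(D-\pi^*\alpha)\bigr)\in\cP(Z).$$
The identity $\bigotimes_j\tau^{j*}\cN'=\rho^*\cN(-D)$ holds on the first side, and hence on the second. The kernel of $\rho^*$ comes from $\Pic^0(W)$. So the norm of $\cN'_2$ is $\cN_2(-D)$ modulo $\pi^*\Pic^0(W_2)$.

\smallskip
{\it Step 2: slopes on the second side.} Suppose that the conclusion of the theorem fails. We claim that
$$\mu_{\max}(\pi'_*(\cN'_2\otimes L))\leq-1\qquad\text{for all }L\in A_2.$$
Otherwise, this direct image contains a semistable subsheaf $M$ of slope greater than $-1$. Put $\cN''=\cN'_2\otimes L$, and let $u:\pi'^*M\to\cN''$ be the adjoint map.

If $M$ has rank $1$, then $\deg M\geq0$. So $\cN''$ is effective after a twist from $\Pic^0(C_2)$. Taking norms contradicts our assumption.

If $M$ has rank at least $2$, then $\ker u\neq0$. This kernel is not $G$-stable, since $M\to\pi'_*\cN''$ is injective. So it is moved by an element $\sigma$ of an inertia group. The map
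$$(u,\sigma^*u):\pi'^*M\to\cN''\oplus\sigma^*\cN''$$
is then generically surjective. It is not surjective at the fixed points of $\sigma$, and there are at least $\ell$ of these. So its image has degree at most $2d_0-\ell$. On the other hand, $\pi'^*M$ is semistable, so the image has degree greater than $-2d$. This contradicts the choice of $\ell$, and proves the claim.

By Lemma \ref{twist} (b), there is a bundle $\cG$ on $C_2$, of slope at least $g_C-\frac12$, such that
\begin{equation}\label{cert}
H^0(Z_2,\cG\otimes\cN'_2\otimes L)=0\qquad\text{for all }L\in A_2.
\end{equation}

\smallskip
{\it Step 3: comparison.} Let $N$ be large and prime to $p$. Since $A$ is $G$-stable, $\varpi:Z_N\to C$ is Galois. Its deck transformations are compatible, through $a_N$, with affine automorphisms of $B$ which preserve the polarization. Take the pair in the last assertion of Lemma \ref{transport}, and multiply its pull-backs under one lift of each element of $G$. We obtain $(\cT,-\varpi^*\alpha')\in\cP(Z_N)$, where $\alpha'$ is supported over $R$ and $0\leq\deg\alpha'=O(N^{-2})$. Its bundles have the form
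$$\cT_i=a_N^*\cL_i^d\otimes L_i\otimes M'_i,\qquad L_i\in A_i,\quad M'_i\in\Pic^0(C_i).$$

Put $\cE_i=\varpi_*(\cN'_i\otimes\cT_i)$, and apply Lemma \ref{FM} (a) with $\cL^d$ in place of $\cL$. On the first side, $\cN'_1$ is effective after a twist from $A_1$ and $\Pic^0(C_1)$. So $\cE_1$ contains a line bundle of degree $0$, and $\mu_{\max}(\cE_1)\geq0$. On the second side, (\ref{cert}) gives $H^0(\cG\otimes\cE_2\otimes M_2'^{-1})=0$. So $\mu_{\max}(\cE_2)\leq-\frac12$ by Riemann--Roch.

Apply Corollary \ref{push} to $\cN'\otimes\cT$, with $\beta$ the pull-back of $D/\ell$. The divisor on $C$ is $\ell^{-1}\alpha|_C+\alpha'$, which has degree $\deg\alpha+\deg\alpha'\geq0$. We obtain $\deg\alpha+\deg\alpha'\geq\lambda/2$. This is false for large $N$.
\end{proof}

\section{Construction of the valuation}\label{s5}

In this section we prove Theorem \ref{main} at a finite level.

\begin{theorem}\label{level}
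Let $T\to X$ be a Galois covering in the tower, with group $G$. Suppose that $T$ has a sparse set of six cusps. Then there exist a valuation ring $\cO$ of $k_1$, a local homomorphism $\cO\to k_2$, a smooth model $\cT$ of $T_1$ over $\cO$, and a $G$-equivariant isomorphism $\cT\otimes_\cO k_2\cong T_2$.
\end{theorem}

\subsection{Prym varieties}

Fix an odd prime $\ell\neq p$. Let $W\to T$ be the \'etale covering with group $\Gamma=H_1(T,\Z/\ell)$. Let $R$ be the inverse image of the six cusps, and fix $w_0\in R$.

Let $\ell_0,\ell_1,\dots$ be the odd primes other than $p$ and $\ell$. For each $j$, choose a character of order $\ell_j$ on $T$, with weight $1/\ell_j$ at three of the six cusps, weight $1-1/\ell_j$ at the other three, and no other ramification. It defines a cyclic covering $W^{(j)}\to W$, with group $\langle\sigma_j\rangle$, which is totally ramified over $R$.

Let $(A^{(j)},\cL^{(j)})$ be a theta datum for the Prym variety of $\sigma_j$. Let $a^{(j)}:W^{(j)}\to B^{(j)}$ be based at the cusp over $w_0$. After multiplying the conjugates of $\cL^{(j)}$, we may assume that it is $\sigma_j$-invariant and very ample. Let $\Xi^{(j)}$ be the finite group of $\sigma_j$-invariant points of $A^{(j)}_2$.

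\begin{lemma}\label{embed}
On each side, $a^{(0)}$ is a closed immersion. An automorphism of $W^{(0)}$ which fixes all the $1$-forms coming from $B^{(0)}$ is the identity.
\end{lemma}

\begin{proof}
These forms make up the non-trivial eigenspaces of $\sigma_0$. Each such eigenspace is the space of sections of a line bundle on $W$ of degree $2g_W-2+\#R/2\geq2g_W+1$, which is very ample. So the ratios of these forms generate the function field of $W^{(0)}$, and the forms have no common zero outside the fixed points of $\sigma_0$. At a fixed point all invariant forms vanish, so some other eigenform does not. This proves the second assertion, and shows that $a^{(0)}$ is unramified.

Suppose that $a^{(0)}(x)=a^{(0)}(y)$ with $x\neq y$. Then $x-y$ is linearly equivalent to a divisor pulled back from $W$, so $x+\sigma_0y\sim y+\sigma_0x$. The curve $W^{(0)}$ is not hyperelliptic, since $\sigma_0$ has odd order and more than four fixed points. So $x$ and $y$ are fixed. The function which realizes the first linear equivalence is then an eigenfunction of $\sigma_0$. Its order is divisible by $\ell_0$ at a third fixed point, but not at $x$. This is impossible.
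\end{proof}

We replace $\cL^{(0)}$ by a high prime-to-$p$ power. Then, on each side and after each twist by $\Xi^{(0)}$, its product with the ideal sheaf of $W^{(0)}$ is globally generated and has no higher cohomology.

For $r\geq0$, let $Z$ be the compositum of $W^{(0)},\dots,W^{(r)}$. Its group $\Gamma'$ over $W$ is cyclic of order $e=\prod\ell_j$. Let $z_0$ be the cusp over $w_0$.

The map $A=\prod A^{(j)}\to\Pic^0(Z)$ is a closed immersion. Indeed, each factor embeds, because $Z\to W^{(j)}$ is totally ramified. If $\sum x_j=0$ for scheme-valued points $x_j$ of $A^{(j)}$, then applying $1-\sigma_j$ shows that $x_j$ is fixed by $\sigma_j$. So $\ell_jx_j=0$ for every $j$, and all the $x_j$ vanish. Thus $A$ and $\cL=\boxtimes\cL^{(j)}$ form a theta datum on $Z$, with $B=\prod B^{(j)}$.

The {\it order} at $x\in B$ of a section on $B$ will mean the order at $z_0$ of its pull-back under $z\mapsto x+a(z)$.

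\begin{proposition}\label{zeros}
Let $\Sigma$ be a finite set of points of $B$ of $\ell$-power order, and let $m_x\geq1$ for $x\in\Sigma$. Suppose that a non-zero section of $\cL_1$ has order at least $m_x$ at every $x\in\Sigma$. Then the same holds for $\cL_2\otimes\xi$, for some $\xi\in\prod\Xi^{(j)}$.
\end{proposition}

\begin{proof}
Choose $\kappa$ with $p^\kappa\geq m_x$ for all $x$. Let $N$ be a large power of $\ell$ with $N\equiv1\pmod{p^\kappa}$, and put $Y=Z_N$. Multiplication by $p^\kappa$ factors through $F^\kappa$. So the germ of $a_N$ at $(z_0,x)$ agrees with $z\mapsto x+a(z)$ modulo the $p^\kappa$th power of the maximal ideal. Our conditions therefore say that a section vanishes on the divisor $D=\sum m_x(z_0,x)$ of $Y$.

The covering $\pi:Y\to W$ has group $B[N]\rtimes\Gamma'$. This group is generated by the conjugates of the inertia group $\Gamma'$, because $1-\sigma_j$ is invertible on $B^{(j)}[N]$.

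Since $a^*\cL_1$ is $\Gamma'$-invariant, its $e$th power comes from $W_1$. So $a_N^*\cL_1^{eN^2}$ comes from $W_1$ as well. Hence there is a $\Gamma'$-invariant pair $(\cN,-\pi^*\alpha)\in\cP(Y)$, with $\cN_1\in a_N^*\cL_1\otimes\pi^*\Pic^0(W_1)$, where $\alpha$ is a multiple of $w_0$ of degree $O(N^{-2})$.

By Lemma \ref{FM} (b), the given section is non-zero on $Y_1$. By Theorem \ref{effective}, some $\cN_2(-D)\otimes\pi^*M_2$ is effective. By Lemma \ref{transport}, $\cN_2\otimes\pi^*M_2=a_N^*\cL_2\otimes M$ with $M\in\Pic^0(Z_2)$. By Lemma \ref{FM} (a), $M$ lies in $A_2$. So this bundle is $a_N^*(\cL_2\otimes\xi)$, where $\xi=M^N$.

The class $a_N^*\xi$ is $\Gamma'$-invariant. The map $a_N^*$ is injective on $\Pic^0(B_2)$, because the kernel of $\Pic^0(Z_2)\to\Pic^0(Y_2)$ is $A_2[N]$. So $\xi$ lies in the finite set $\prod\Xi^{(j)}$, which does not depend on $N$. By Lemma \ref{FM} (b), the section extends to $B_2$.
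\end{proof}

\subsection{Linear systems of equations}

Consider the finitely many vector spaces
$$H_1=H^0(B^{(0)}_1,\cL^{(0)}_1),\qquad H_{2,\xi}=H^0(B^{(0)}_2,\cL^{(0)}_2\otimes\xi)\quad(\xi\in\Xi^{(0)}).$$
They have a common dimension $h$. In each of them, let $\cI$ be the subspace of sections vanishing on $W^{(0)}$. These subspaces have a common dimension $h'$.

A {\it system} in unknown sections $s_1,\dots,s_m$ is a finite list of conditions of the two forms
\begin{equation}\label{system}
\sum_{i\in I}s_i(x)=0,\qquad\qquad s_i\in\cI.
\end{equation}
Here $I\subseteq\{1,\dots,m\}$, and $x\in B^{(0)}$ has $\ell$-power order. A system can be read in each of our spaces.

\begin{proposition}\label{systems}
A system which has a non-zero solution in $H_1$ has a non-zero solution in some $H_{2,\xi}$.
\end{proposition}

\begin{proof}
Put $d_0=\deg a^{(0)*}\cL^{(0)}$. Since $\sum1/\ell_j$ diverges, we can choose $r$ and a partition of $\{1,\dots,r\}$ into blocks $J_1,\dots,J_m$ such that $\sum_{j\in J_i}1/\ell_j>d_0$ for every $i$.

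Put $h_j=h^0(\cL^{(j)})$. By Lemma \ref{torsion}, for $0\leq j\leq r$ there is a set $\Sigma_j$ of $h_j+1$ points of $\ell$-power order which is in linearly general position for $\cL^{(j)}_1$ and for every $\cL^{(j)}_2\otimes\xi$ with $\xi\in\Xi^{(j)}$. For $j\geq1$, single out three points $x_j^0,x_j^1,x_j^*$ of $\Sigma_j$. The sections vanishing at the other points have a basis $u_j,v_j$ with
$$u_j(x_j^1)=0,\qquad v_j(x_j^0)=0,\qquad u_j(x_j^*)=v_j(x_j^*)\neq0.$$

We impose conditions on a section $s$ of $\cL_1$, or of $\cL_2\otimes\xi$. First, let $s$ vanish at each point of $\prod\Sigma_j$ whose $j$th coordinate is outside $\{x_j^0,x_j^1,x_j^*\}$ for some $j\geq1$. By the K\"unneth formula, this means that
$$s=\sum_{J\subseteq\{1,\dots,r\}}s_J\prod_{j\in J}v_j\prod_{j\notin J}u_j,$$
where the $s_J$ are sections on $B^{(0)}$. Let $x^J$ have coordinates $x_j^1$ for $j\in J$, and $x_j^0$ otherwise. For each $J$ which is not a block, let $s$ vanish on $\Sigma_0\times\{x^J\}$. This says that $s_J=0$. The remaining coefficients are our unknowns $s_i=s_{J_i}$.

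Consider the point with first coordinate $x$, with $j$th coordinate $x_j^*$ for $j\in\bigcup_{i\in I}J_i$, and with $j$th coordinate $x_j^0$ otherwise. The vanishing of $s$ there is the first condition in (\ref{system}).

Now consider the point $(0,x^{J_i})$. The map $Z\to W^{(j)}$ has ramification index $e/\ell_j$ at $z_0$. So for $i'\neq i$, the term containing $s_{i'}$ has order at least $\sum_{j\in J_{i'}}e/\ell_j>ed_0$. The term containing $s_i$ is a unit times the pull-back of $s_i$ to $Z$. That pull-back has order at most $ed_0$ unless $s_i\in\cI$. So $s$ has order greater than $ed_0$ at this point if and only if $s_i\in\cI$.

Thus the system is equivalent to a list of conditions as in Proposition \ref{zeros}, and the list is the same in all our spaces.
\end{proof}

\subsection{Proof of Theorem \ref{level}}

There is $m_0$ such that every closed subscheme of $\mathbb P^{h-1}$ with the Hilbert polynomial of $B^{(0)}$ is cut out by forms of degree $m_0$. Choose a finite set $\Sigma\supseteq B^{(0)}[\ell]$ of points of $\ell$-power order on which no non-zero section of any $(\cL_2^{(0)}\otimes\xi)^{m_0}$ vanishes.

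Next choose general points $x_1,\dots,x_h,x_*$ of $\ell$-power order; by Lemma \ref{torsion}, they can be general for all our spaces at once. Each space then has a basis $e_1,\dots,e_h$ with the following properties.
\begin{itemize}
\item Evaluation at $x_\nu$ is proportional to the $\nu$th coordinate. Evaluation at $x_*$ is proportional to the sum of the coordinates.
\item Evaluation at $x\in\Sigma$ is proportional to a linear form with coefficients $(1,c_{x,2},\dots,c_{x,h})$.
\item $\cI$ has a basis of the form $e_\mu+\sum_{\nu>h'}c_{\mu,\nu}e_\nu$, for $1\leq\mu\leq h'$.
\end{itemize}
Let $\mathbf c$ be the list of all the $c_{x,\nu}$ and $c_{\mu,\nu}$. It has a value $\mathbf c_1$ over $k_1$, and values $\mathbf c_{2,\xi}$ over $k_2$.

Represent a scalar unknown $y$ by the section $ye_1$. Being a multiple of $e_\nu$ is a list of conditions (\ref{system}). The section $-ye_\nu$ is the unique multiple of $e_\nu$ whose sum with $ye_1$ vanishes at $x_*$. Repeating this, we may use $\pm ye_\nu$ as auxiliary unknowns. A system can therefore express each of the following equations.
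\begin{itemize}
\item $y_1+\dots+y_l=0$. Evaluate the sum at $x_1$.
\item $y'+c_{x,\nu}y=0$. Evaluate $y'e_1+ye_\nu$ at $x$.
\item $y'+c_{\mu,\nu}y=0$. Let $s$ be the unique element of $\cI$ for which $s-ye_\mu$ vanishes at $x_1,\dots,x_{h'}$, and evaluate $s+y'e_\nu$ at $x_\nu$.
\end{itemize}

Let $P$ be a polynomial over $\F_p$. By chaining such equations, we obtain a system in which every unknown is determined by one scalar $y$, and whose only constraint is $P(\mathbf c)y=0$. By Proposition \ref{systems}, $P(\mathbf c_1)=0$ implies that $P(\mathbf c_{2,\xi})=0$ for some $\xi$. By prime avoidance, one $\xi$ works for all $P$. So there is a ring homomorphism
$$\F_p[\mathbf c_1]\to k_2,\qquad\mathbf c_1\mapsto\mathbf c_{2,\xi}.$$
Extend it to a local homomorphism $\cO\to k_2$, where $\cO$ is a valuation ring of $k_1$.

Let $\mathcal W\subseteq\mathcal A\subseteq\mathbb P^{h-1}_\cO$ be the flat closures of $W_1^{(0)}\subseteq B_1^{(0)}$. The fibre of $\mathcal A$ over $k_2$ contains the points of $\Sigma$ on the second side. By the choice of $\Sigma$, it contains $B_2^{(0)}$. The Hilbert polynomials agree, so it equals $B_2^{(0)}$. The fibre of $\mathcal W$ lies in the subscheme of $B_2^{(0)}$ cut out by $\cI$, which is $W_2^{(0)}$. Again the Hilbert polynomials force equality. So $\mathcal W$ is a smooth curve over $\cO$, and $\mathcal A$ is an abelian scheme (cf. \cite[Theorem 6.14]{MFK}).

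The group $\Gamma\times\langle\sigma_0\rangle$ acts on $W_1^{(0)}$ and on the polarized abelian variety $B_1^{(0)}$. These actions extend to $\mathcal W$ and $\mathcal A$. On the fibre $B_2^{(0)}$, the resulting action agrees with the given one on the $\ell$-torsion points, which lie in $\Sigma$. By Serre's lemma, an automorphism of a polarized abelian variety which fixes these points is trivial. So the two actions on $B_2^{(0)}$ coincide. The map $a^{(0)}$ is equivariant up to translations, so by Lemma \ref{embed} the two actions on $W_2^{(0)}$ coincide as well.

The quotient $\cT=\mathcal W/(\Gamma\times\langle\sigma_0\rangle)$ is therefore a smooth model of $T_1$ with fibre $T_2$. Under it, the $\Gamma$-covering $W_1$ specializes to the $\Gamma$-covering $W_2$. This means that specialization and $\phi$ induce the same isomorphism
$$H_1(T_1,\Z/\ell)\to H_1(T_2,\Z/\ell).$$
The action of $G$ on $T_1$ extends to $\cT$. The resulting action on $T_2$ agrees with the given one on $H_1(T_2,\Z/\ell)$. Since $T_2$ has genus at least $2$, Serre's lemma shows that the two actions are equal. \qed

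\section{Proofs of the main results}\label{s6}

In this section we pass to the limit over all coverings, and deduce the statements of the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
Consider the Galois coverings $T\to X$ in the tower which ramify over every marked point and have a sparse set of six cusps. They are cofinal, since \'etale coverings increase both the genus and the number of cusps.

Let $\mathcal R$ be the strict henselization, at the geometric point $X_2^\bp$, of the moduli stack over $\F_p$. Let $\cX_{\mathcal R}^\bp$ be the universal curve. Each $G$-covering $T_2$ extends uniquely to a tame $G$-covering $\cT_{\mathcal R}$ of $\cX_{\mathcal R}^\bp$. Let $I_T$ be the scheme of $G$-equivariant isomorphisms between $\cT_{\mathcal R}$ and $T_1$ over $\operatorname{Spec}(\mathcal R\otimes_{\F_p}k_1)$. It is finite over this base, hence affine. Passing to quotients makes the $I_T$ into an inverse system.

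Each $I_T$ is non-empty. To see this, take $\cO$ and $\cT$ from Theorem \ref{level}. The action of $G$ on the special fibre is faithful and tame. So $\cT/G$, marked by the branch locus, is a smooth model of $X_1^\bp$ with fibre $X_2^\bp$. Since $\cO$ is strictly henselian, this model is classified by a local homomorphism $\mathcal R\to\cO$. By uniqueness of liftings, $\cT\cong\cT_{\mathcal R}\otimes\cO$. This gives a $k_1$-point of $I_T$.

A filtered inverse limit of non-empty affine schemes is non-empty. So there exist an algebraically closed field $K\supseteq k_1$, a homomorphism $\mathcal R\to K$, and compatible equivariant isomorphisms $\cT_{\mathcal R}\otimes K\cong T_1\otimes K$ for all $T$.

Let $\cO'$ be a valuation ring of $K$ which dominates the image of $\mathcal R$. Then $\cX_{\mathcal R}^\bp\otimes\cO'$ is a smooth model of $X_1^\bp\otimes K$. Its special fibre is identified with $X_2^\bp$ over a common extension $\Omega$ of the two fields. The associated specialization homomorphism pulls the $\Pi_2$-torsor $\varprojlim T_2$ back to $\varprojlim T_1$. So does $\phi$, and hence the two are conjugate. Finally, the stable model of $X_1^\bp$ over $\cO=\cO'\cap k_1$ becomes this smooth model over $\cO'$. So it is smooth, and it defines the same homomorphism.
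\end{proof}

\begin{proof}[Proof of Theorem \ref{isom}]
The two curves have the same type by \cite[Theorem 4.2]{Y}. By Theorem \ref{main} for $\phi$ and $\phi^{-1}$, their moduli points specialize to each other. So they are the same point $q$.

The valuation ring $\cO$ attached to $\phi$ then contains the field $k(q)$. Since $k_1$ is algebraic over $k(q)$, we have $\cO=k_1$. So $\phi$ is induced by an isomorphism $X^\bp_{1,\Omega}\cong X^\bp_{2,\Omega}$. The images of $k_1$ and $k_2$ in $\Omega$ coincide, since each is the algebraic closure of $k(q)$. The scheme of isomorphisms between pointed stable curves is finite, so our isomorphism is defined over this common subfield.
\end{proof}

\begin{proof}[Proof of Corollary \ref{weak}]
(a) A specialization homomorphism gives a morphism $\operatorname{Spec}\cO\to M_{g,n,\F_p}$ which sends the generic point to $q_1$ and the closed point to $q_2$. So Theorem \ref{main} proves both conjectures, and also their pro-solvable versions. In particular, the maps to $\Pi_{g,n}$ and $\Pi_{g,n}^{\rm sol}$ are bijective. They are continuous by \cite[Theorem 3.5]{Y}.

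By \cite[Proposition 3.6 (a)]{Y}, the closure of the class of a group consists of the classes of those fundamental groups which are quotients of it. So the image of the closure of any point $q$ is closed. Every closed subset of $M_{g,n,\F_p}$ is a finite union of such closures. Hence the two maps are closed.

(b) By \cite[Theorem 4.2]{Y}, an isomorphism of admissible fundamental groups induces an isomorphism of dual semi-graphs. It also induces isomorphisms of the vertex groups which are compatible with the edge groups. Under our hypothesis, each vertex group is the tame fundamental group of an affine hyperbolic curve. Theorem \ref{isom} realizes these isomorphisms by isomorphisms of the minimal models. They induce the given bijections on edges, because they induce the given maps on inertia groups.
\end{proof}

\end{document}
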